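\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\X}{{\sf X}}
\newcommand{\Y}{{\sf Y}}
\newcommand{\sx}{{\sf x}}
\newcommand{\sy}{{\sf y}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{{\sf E}}
\newcommand{\D}{{\rm D}}
\renewcommand{\d}{{\rm d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\title{Partial derivatives on arbitrary metric measure spaces}
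\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Sobolev calculus on the product of two metric measure spaces $\X,\Y$. We obtain:
\begin{itemize}
\item[i)] The solution of the tensorization problem: for all $\X,\Y$ and all $p\in[1,\infty]$, a function in $L^p$ belongs to $W^{1,p}(\X\times\Y)$ if and only if it has both partial gradients in $L^p$, and then $|\D f|^2=|\D_\sx f|^2+|\D_\sy f|^2$.
\item[ii)] The density of $W^{1,p}(\X)\otimes W^{1,p}(\Y)$ in $W^{1,p}(\X\times\Y)$, $p<\infty$, when the two factors are separable. Separability cannot be dropped.
\item[iii)] Schwarz's theorem on mixed derivatives, with no hypothesis on $\X,\Y$.
\item[iv)] The characterization of $H^{2,2}(\X\times\Y)$ in terms of sections, for $\RCD$ spaces.
\end{itemize}
The main tool is a nonlinear, order preserving regularization in one variable which does not increase the energy in the other.
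\end{abstract}

\tableofcontents

\section{Introduction}
On the product of two Riemannian manifolds, a function which is Sobolev in each variable, with $p$-integrable partial derivatives, is Sobolev, and
\begin{equation}\label{eq:i1}
|\d f|^2=|\d_\sx f|^2+|\d_\sy f|^2.
\end{equation}
If in addition one of its mixed derivatives is $p$-integrable, so is the other, and up to transposition
\begin{equation}\label{eq:i2}
\d_\sx\d_\sy f=\d_\sy\d_\sx f.
\end{equation}

Gigli and Rigoni \cite{GR} developed this calculus for pairs of metric measure spaces subject to \cite[Assumption 2.5]{GR}. That assumption has two parts: the statement about \eqref{eq:i1} holds for $p=2$ (\emph{tensorization}), and the partial differentials are essentially separably valued (\emph{strong measurability of the sections}). They raised the possibility that it always holds. For infinitesimally Hilbertian spaces satisfying it they proved \eqref{eq:i2}. For $\RCD$ spaces they also described $W^{2,2}(\X\times\Y)$ through sections, and left open the corresponding description of $H^{2,2}(\X\times\Y)$.

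The tensorization problem goes back to Ambrosio, Gigli and Savar\'e \cite{AGS2}, who treated $\RCD$ spaces. It was then solved for two doubling spaces with a Poincar\'e inequality (PI spaces) in \cite{APS}, and when one factor is an interval in \cite{GH}. The case where just one factor is PI is studied in \cite{ERS1}, if the other has a $p$-weak differentiable structure, and in \cite{GGN}, for $p=2$ and up to constants. The work closest to ours is that of Eriksson-Bique, Rajala and Soultanis \cite{ERS2}. For $p\in(1,\infty)$ and general spaces they prove the inequality $\geq$ in \eqref{eq:i1} for $f\in W^{1,p}(\X\times\Y)$, with equality on the algebraic tensor product $W^{1,p}(\X)\otimes W^{1,p}(\Y)$. They deduce tensorization for $p=2$ when both Sobolev norms are equivalent to those of Dirichlet forms, which covers infinitesimally Hilbertian spaces. They also ask whether, for $p\in[1,\infty)$, the algebraic tensor product is dense among functions with partial gradients in $L^p$ whenever $W^{1,p}(\X)$ and $W^{1,p}(\Y)$ are separable.

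\bigskip

The results of this paper are the following.
\begin{itemize}
\item[i)] Tensorization holds for all spaces and all $p\in[1,\infty]$, with the exact pointwise identity (Theorem \ref{thm:main}). The space $BV$ tensorizes too (Theorem \ref{thm:bv}), but there the Euclidean formula fails (Example \ref{ex:bv}).
\item[ii)] For $p<\infty$, the closure of $W^{1,p}(\X)\otimes W^{1,p}(\Y)$ consists exactly of the functions with strongly measurable sections (Theorem \ref{thm:dens}). This answers the question of \cite{ERS2} affirmatively. The assumption of \cite{GR} holds as soon as $W^{1,2}(\X)$ and $W^{1,2}(\Y)$ are separable, but its second part is false in general (Example \ref{ex:nonsep}).
\item[iii)] Schwarz's theorem holds for all spaces and all $p\in[1,\infty)$ (Theorem \ref{thm:schwarz}).
\item[iv)] On products of $\RCD(K,\infty)$ spaces, the question on $H^{2,2}$ asked after \cite[Theorem 4.7]{GR} has a positive answer, as does its analogue for vector fields (Theorem \ref{thm:H}).
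\end{itemize}

Earlier proofs of tensorization regularize with a linear operator, such as the heat flow or a discrete convolution. On a general space no suitable linear operator is known, and we use the nonlinear resolvent of the energy on $\X$. It preserves order and mass and commutes with the addition of constants. Formally, its linearization is therefore doubly stochastic, and by Jensen's inequality it cannot increase any convex energy in the variable $y$. Section \ref{se:reg} makes this rigorous through a finite dimensional interpolation.

\section{Notation and preliminaries}
A metric measure space $(\X,{\sf d}_\X,\mm_\X)$ is a complete separable metric space with a non-zero Borel measure which is finite on bounded sets. We fix conjugate exponents $p,q\in[1,\infty]$. Weak convergence in $L^p$ always means convergence in duality with $L^q$.

\subsection{Sobolev functions}
A \emph{test plan} is a probability measure $\pi$ on $C([0,1],\X)$, concentrated on absolutely continuous curves, such that $({\rm e}_t)_*\pi\le C\mm_\X$ for some $C$ and all $t$, and $|\dot\gamma_t|\in L^q(\pi\otimes\d t)$. Here ${\rm e}_t(\gamma)=\gamma_t$. A function $0\le G\in L^p(\X)$ is a \emph{weak upper gradient} of a Borel function $u$ if
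\begin{equation}\label{eq:wug}
\int|u(\gamma_1)-u(\gamma_0)|\,\d\pi\le\iint_0^1G(\gamma_t)|\dot\gamma_t|\,\d t\,\d\pi
\end{equation}
for all test plans. We write $S^p(\X)$ for the class of functions having one, and $W^{1,p}(\X)=L^p\cap S^p(\X)$. See \cite{AGS1,AILP1} for this definition and its relation to the others.

Recall that \eqref{eq:wug} holds for all test plans if and only if, for all test plans,
\begin{equation}\label{eq:curve}
u\circ\gamma\in W^{1,1}(0,1)\quad\text{and}\quad|(u\circ\gamma)'_t|\le G(\gamma_t)|\dot\gamma_t|\ \text{ for a.e.\ }t,\qquad\text{for $\pi$-a.e.\ }\gamma.
\end{equation}
The implication from \eqref{eq:curve} to \eqref{eq:wug} holds plan by plan. It follows that the minimum of two weak upper gradients is another one, and that there is a least one, $|\D u|$. It is local: $|\D u|=|\D v|$ a.e.\ on $\{u=v\}$. The space $W^{1,p}(\X)$ is a Banach space with its usual norm.

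A test plan determines $\sigma_\pi,\rho_\pi\in L^q(\X)$ by
\[
\sigma_\pi\mm_\X=({\rm e}_1)_*\pi-({\rm e}_0)_*\pi,\qquad\int G\rho_\pi\,\d\mm_\X=\iint_0^1G(\gamma_t)|\dot\gamma_t|\,\d t\,\d\pi\quad\forall G\in L^p(\X).
\]
Thus, by Fatou's lemma, \eqref{eq:wug} is stable under a.e.\ convergence of $u$ and weak convergence of $G$.

\begin{remark}\label{re:finite}
It is enough to check \eqref{eq:wug} on plans whose curves lie in a fixed bounded set. Hence, for $G\in L^p(\mm_\X)$, being a weak upper gradient is unaffected if $\mm_\X$ is replaced by $w\mm_\X$, where $0<w\le1$ is bounded away from zero on bounded sets. We can choose $w$ so that $w\mm_\X$ is finite.
\end{remark}

The next lemma is an elementary form of the existence of master test plans \cite{Pas}.
\begin{lemma}\label{le:count}
There are test plans $(\pi_j)_{j\in\mathbb N}$ such that $0\le G\in L^p(\X)$ is a weak upper gradient of $u\in L^p(\X)$ if and only if $\int u\sigma_{\pi_j}\,\d\mm_\X\le\int G\rho_{\pi_j}\,\d\mm_\X$ for all $j$.
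\end{lemma}
\begin{proof}
The set of all pairs $(\sigma_\pi,\rho_\pi)$ has a countable subset which is dense for the duality with $L^p\times L^p$. Indeed, $L^q$ is separable if $q<\infty$, and balls of $L^\infty$ are weakly$^*$ compact and metrizable. If the inequality holds on this subset, it holds for every test plan. Given $\pi$, apply it to the test plan obtained by reversing the curves with $u(\gamma_1)<u(\gamma_0)$: this gives \eqref{eq:wug}. The converse is clear.
\end{proof}

For $p<\infty$ we use the cotangent module $L^p(T^*\X)$ and the differential $\d\colon S^p(\X)\to L^p(T^*\X)$, which satisfies $|\d u|=|\D u|$; see \cite{Gig} and, for general $p$, \cite{AILP2}. The differential is linear, local and closed, and it obeys the Leibniz and chain rules.

\subsection{Partial gradients}
Fix a norm on $\R^2$ with $\|(a,b)\|=\|(|a|,|b|)\|$, and let $\|\cdot\|_*$ be its dual. We give $\X\times\Y$ the distance $\|({\sf d}_\X,{\sf d}_\Y)\|$ and the measure $\mm=\mm_\X\otimes\mm_\Y$. A curve $\gamma=(\alpha,\beta)$ has speed $\|(|\dot\alpha_t|,|\dot\beta_t|)\|$.

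\begin{definition}
An \emph{$\sx$-gradient} of $f\in L^p(\X\times\Y)$ is a function $0\le A\in L^p(\X\times\Y)$ such that $A(\cdot,y)$ is a weak upper gradient of $f(\cdot,y)$ for a.e.\ $y$. We define $\sy$-gradients symmetrically. The Beppo Levi space $J^{1,p}(\X,\Y)$ consists of the functions having both.
\end{definition}

\begin{lemma}\label{le:partial}
The following hold, together with their analogues in the variable $y$.
\begin{itemize}
\item[i)] If $f$ has an $\sx$-gradient, it has a least one, $|\D_\sx f|$, and $|\D_\sx f|(\cdot,y)=|\D(f(\cdot,y))|$ for a.e.\ $y$.
\item[ii)] If $A_n$ is an $\sx$-gradient of $f_n$, and $f_n\to f$, $A_n\to A$ weakly in $L^p$, then $A$ is an $\sx$-gradient of $f$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The family of $\sx$-gradients is stable under minima and decreasing limits, so it has a least element $A$. Let $\Theta$ be the Polish space of classes of Borel maps $\X\to[0,1]$, with local convergence in measure. Fix Borel representatives of $f,A$ whose sections are in $L^p(\X)$. Consider the set of $(y,\theta)\in\Y\times\Theta$ such that $\theta A(\cdot,y)$ is a weak upper gradient of $f(\cdot,y)$ different from $A(\cdot,y)$. It is Borel by Lemma \ref{le:count}. The Jankov--von Neumann theorem gives a measurable selection $y\mapsto\theta_y$ on its projection to $\Y$; put $\theta_y=1$ elsewhere. A jointly measurable version of $\theta_y(x)A(x,y)$ is an $\sx$-gradient, hence equals $A$. So the projection is negligible, which is the claim.

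(ii) Multiply the inequalities of Lemma \ref{le:count} by the indicator of a bounded Borel subset of $\Y$, integrate in $y$ and pass to the limit.
\end{proof}

\section{First order calculus on the product space}
The main result of the paper is the following.
\begin{theorem}[Tensorization]\label{thm:main}
Let $\X,\Y$ be metric measure spaces and $p\in[1,\infty]$. Then $W^{1,p}(\X\times\Y)=J^{1,p}(\X,\Y)$, and every $f$ in this space satisfies
\[
|\D f|=\big\|(|\D_\sx f|,|\D_\sy f|)\big\|_*\qquad\mm\text{-a.e.}
\]
In particular $|\D f|^2=|\D_\sx f|^2+|\D_\sy f|^2$ for the Euclidean product distance.
\end{theorem}
It is the combination of Propositions \ref{prop:upper} and \ref{prop:lower} below.

\subsection{Regularization in one variable}\label{se:reg}
In this subsection $\mm_\X$ and $\mm_\Y$ are finite.
\begin{definition}
A functional $\E\colon L^2(\X)\to[0,\infty]$ is \emph{admissible} if it is convex and lower semicontinuous, $\E(0)=0$, and for all $u,v\in L^2(\X)$ and $c\in\R$
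\[
\E(u+c)=\E(u),\qquad\E(u\vee v)+\E(u\wedge v)\le\E(u)+\E(v).
\]
For $\tau>0$, its \emph{resolvent} $R_\tau u$ is the unique minimizer of $\psi\mapsto\E(\psi)+\tau^{-1}\|\psi-u\|^2_{L^2}$.
\end{definition}
The following properties are classical, see \cite{CG,AGS1}.
\begin{lemma}\label{le:res}
We have $R_\tau(u+c)=R_\tau u+c$ and $\int R_\tau u\,\d\mm_\X=\int u\,\d\mm_\X$. If $u\le v$, then $R_\tau u\le R_\tau v$. In particular $\|R_\tau u\|_{L^\infty}\le\|u\|_{L^\infty}$.
\end{lemma}
\begin{proof}
The first identity is clear, and the second follows by adding constants to the minimizer. Let $u\le v$, $\varphi=R_\tau u$ and $\psi=R_\tau v$. Pointwise,
\[
(\varphi\wedge\psi-u)^2+(\varphi\vee\psi-v)^2-(\varphi-u)^2-(\psi-v)^2=-2(\varphi-\psi)^+(v-u)\le0.
\]
So the pair $(\varphi\wedge\psi,\varphi\vee\psi)$ does at least as well as $(\varphi,\psi)$ in the sum of the two minimum problems. By uniqueness $\varphi\wedge\psi=\varphi$. The last claim follows since $R_\tau$ fixes constants.
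\end{proof}

Given a Borel partition $U_1,\dots,U_N$ of $\X$ into sets of positive measure, we write
\[
M_iF(y):=\frac1{\mm_\X(U_i)}\int_{U_i}F(x,y)\,\d\mm_\X(x).
\]
\begin{proposition}\label{prop:key}
Let $\E$ be admissible, $\tau\in(0,1)$, and let $f\colon\X\times\Y\to[-L,L]$ be Borel with $I:=\int\E(f(\cdot,y))\,\d\mm_\Y(y)<\infty$. There exist a partition $U_1,\dots,U_N$ as above, finitely many $\psi_k\in L^\infty(\X)$ with $\E(\psi_k)<\infty$, and functions $0\le\Lambda_k\in C^\infty_c(\R^N)$ such that, putting
\[
g_i:=M_if,\quad\lambda_k:=\Lambda_k\circ g,\quad h(x,y):=\sum_k\psi_k(x)\lambda_k(y),\quad K_i(x,t):=\sum_k\psi_k(x)\partial_i\Lambda_k(t),
\]
the following hold:
\begin{itemize}
\item[a)] $\sum_k\lambda_k=1$ and $\int\sum_k\lambda_k\E(\psi_k)\,\d\mm_\Y\le I+\tau$;
\item[b)] $|h|\le L+2$ and $\|h-f\|^2_{L^2}\le2\tau(I+2\tau)$;
\item[c)] for all $x\in\X$ and $t\in[-L,L]^N$,
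\[
K_i(x,t)\ge0,\qquad\sum_iK_i(x,t)=1,\qquad\int K_i(\cdot,t)\,\d\mm_\X=\mm_\X(U_i).
\]
\end{itemize}
\end{proposition}
\begin{proof}
For $t\in\R^N$ let $u_t:=\sum_it_i\chi_{U_i}$. By martingale convergence we can choose the partition so that $\int\|f(\cdot,y)-u_{g(y)}\|^2_{L^2}\,\d\mm_\Y\le\tau^2/4$. Fix $\eps\in(0,1)$ with $2\eps\,\mm(\X\times\Y)^{1/2}\le\tau/2$, and put
\[
\psi_k:=R_\tau u_k\qquad\text{for }k\in\eps\mathbb Z^N.
\]
Let $\mathbf 1=(1,\dots,1)$. By Lemma \ref{le:res}, outside a negligible subset of $\X$ we have
\begin{equation}\label{eq:lattice}
|\psi_k|\le|k|_\infty,\qquad\psi_{k+\eps\mathbf 1}=\psi_k+\eps,\qquad\psi_k\le\psi_{k'}\ \text{ if $k\le k'$ componentwise}.
\end{equation}
Setting $\psi_k:=k_1$ on that subset, these relations hold everywhere.

We interpolate by random rounding; this is a mollified form of the Lov\'asz extension \cite{Lov}. Let $\xi$ be a centered random vector with density in $C_c^\infty((-1,1)^N)$, and let $\zeta$ be uniform in $[0,1]$ and independent of $\xi$. With integer parts taken componentwise, define
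\[
\kappa(t):=\eps\lfloor t/\eps+\xi+\zeta\mathbf 1\rfloor,\qquad\Lambda_k(t):=\mathbb P(\kappa(t)=k),\qquad\Psi(x,t):=\mathbb E\,\psi_{\kappa(t)}(x)=\sum_k\psi_k(x)\Lambda_k(t).
\]
The $\Lambda_k$ are smooth and sum to $1$, and $\Lambda_k(t)=0$ if $|t-k|_\infty>2\eps$. In the statement we retain the indices with $|k|_\infty\le L+3\eps$, since the other $\Lambda_k$ vanish near $[-L,L]^N$. Thus $h(x,y)=\Psi(x,g(y))$, $|h|\le L+2$, and $K_i=\partial_{t_i}\Psi$ on $\X\times[-L,L]^N$.

\emph{Proof of (c).} By \eqref{eq:lattice}, $\Psi(x,\cdot)$ is non-decreasing in each variable, so $K_i\ge0$. Next, for $z\in\R^N$ the function $r\mapsto\psi_{\eps\lfloor z+r\mathbf 1\rfloor}(x)-\eps r$ is $1$-periodic. Averaging in $\zeta$ gives $\Psi(x,t+s\mathbf 1)=\Psi(x,t)+s$ for all $s\in\R$, so $\sum_iK_i=1$. Finally $\int_0^1\lfloor a+r\rfloor\,\d r=a$ for $a\in\R$, hence $\mathbb E\kappa(t)=t$. As $R_\tau$ preserves integrals, $\int\Psi(\cdot,t)\,\d\mm_\X=\sum_i\mm_\X(U_i)t_i$. Differentiating in $t_i$ gives the last identity.

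\emph{Proof of (a) and (b).} By the choice of the partition and of $\eps$,
\begin{equation}\label{eq:close}
\int\sum_k\lambda_k(y)\|f(\cdot,y)-u_k\|^2_{L^2}\,\d\mm_\Y(y)\le\tau^2.
\end{equation}
Use $f(\cdot,y)$ as a competitor in the problem defining $\psi_k$, multiply by $\lambda_k(y)$, sum and integrate:
\[
\int\sum_k\lambda_k\Big(\E(\psi_k)+\tau^{-1}\|\psi_k-u_k\|_{L^2}^2\Big)\,\d\mm_\Y\le I+\tau.
\]
This gives (a). Together with \eqref{eq:close} and convexity it also gives $\|h-f\|_{L^2}^2\le2\tau(I+\tau)+2\tau^2$.
\end{proof}

To these data we associate the linear operator
\begin{equation}\label{eq:T}
TF(x,y):=\sum_iK_i(x,g(y))\,M_iF(y).
\end{equation}
Let $\Phi\colon[0,\infty)\to[0,\infty]$ be convex and lower semicontinuous, and let $0\le F\in L^1(\mm)$. By (c) and two applications of Jensen's inequality,
\begin{equation}\label{eq:jensen}
\int\Phi(TF)\,\d\mm\le\sum_i\mm_\X(U_i)\int\Phi(M_iF)\,\d\mm_\Y\le\int\Phi(F)\,\d\mm.
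\end{equation}

\subsection{From the factors to the product}
\begin{proposition}\label{prop:upper}
Let $f\in J^{1,p}(\X,\Y)$, $A=|\D_\sx f|$ and $B=|\D_\sy f|$. For every test plan $\pi$ on $\X\times\Y$, writing $\gamma=(\alpha,\beta)$, we have
\begin{equation}\label{eq:upper}
\int|f(\gamma_1)-f(\gamma_0)|\,\d\pi\le\iint_0^1\Big(A(\gamma_t)|\dot\alpha_t|+B(\gamma_t)|\dot\beta_t|\Big)\,\d t\,\d\pi.
\end{equation}
Consequently $f\in W^{1,p}(\X\times\Y)$ and $|\D f|\le\|(A,B)\|_*$.
\end{proposition}
\begin{proof}
As in Remark \ref{re:finite}, we may assume that the measures are finite. Truncation does not increase $A$ and $B$, so by Fatou's lemma we may also assume that $f$ is bounded.

\emph{Step 1: the energy.} Choose $\Phi$ as follows.
\begin{itemize}
\item[-] If $1<p<\infty$, let $\Phi(s)=s^p$.
\item[-] If $p=1$, let $\Phi$ be finite, convex, strictly increasing and superlinear, with $\Phi(0)=0$ and $\Phi(A),\Phi(B)\in L^1$. It exists by de la Vall\'ee Poussin's theorem.
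\item[-] If $p=\infty$, let $\Phi(s)=s$ for $s\le\|A\vee B\|_{L^\infty}$ and $\Phi(s)=\infty$ otherwise.
\end{itemize}
In each case, both on $\X$ and on $\X\times\Y$, the sets $\{G\ge0:\int\Phi(G)\le C\}$ are weakly sequentially compact in $L^p$. Put $\E(u):=\int\Phi(|\D u|)\,\d\mm_\X$ for $u\in L^2\cap S^p(\X)$, and $\E:=\infty$ elsewhere. This compactness and the stability of \eqref{eq:wug} show that $\E$ is lower semicontinuous. It is convex and invariant under the addition of constants, and the lattice inequality holds by locality. So $\E$ is admissible, and $I=\int\Phi(A)\,\d\mm<\infty$.

\emph{Step 2: the approximations.} Apply Proposition \ref{prop:key} with parameter $\tau$, call $h_\tau$ the resulting function, and put
\[
A_\tau(x,y):=\sum_k\lambda_k(y)|\D\psi_k|(x),\qquad B_\tau:=TB.
\]
By (a), convexity and \eqref{eq:jensen},
\begin{equation}\label{eq:bounds}
\int\Phi(A_\tau)\,\d\mm\le\int\Phi(A)\,\d\mm+\tau,\qquad\int\Phi(B_\tau)\,\d\mm\le\int\Phi(B)\,\d\mm.
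\end{equation}
Clearly $A_\tau$ is an $\sx$-gradient of $h_\tau$. Averaging \eqref{eq:wug} over $x\in U_i$ shows that $M_iB$ is a weak upper gradient of $g_i$. Since $K_i\ge0$, the chain rule and \eqref{eq:curve} show that $B_\tau$ is a $\sy$-gradient of $h_\tau$.

As the measures are finite, the two projections of $\pi$ are test plans. So for $\pi$-a.e.\ $\gamma$ the finitely many functions $\psi_k\circ\alpha$ and $g_i\circ\beta$ are in $W^{1,1}(0,1)$. Then so is $h_\tau\circ\gamma$, and
\[
\begin{split}
|(h_\tau\circ\gamma)'_t|&=\Big|\sum_k\lambda_k(\beta_t)(\psi_k\circ\alpha)'_t+\sum_iK_i(\alpha_t,g(\beta_t))(g_i\circ\beta)'_t\Big|\\
&\le A_\tau(\gamma_t)|\dot\alpha_t|+B_\tau(\gamma_t)|\dot\beta_t|.
\end{split}
\]
Integrating, \eqref{eq:upper} holds for the triple $(h_\tau,A_\tau,B_\tau)$.

\emph{Step 3: the limit.} By (b) and \eqref{eq:bounds}, along some sequence $\tau\to0$ we have $h_\tau\to f$ boundedly and a.e., while $A_\tau\to A_0$ and $B_\tau\to B_0$ weakly in $L^p$. Lemma \ref{le:partial} gives $A_0\ge A$, and \eqref{eq:bounds} gives $\int\Phi(A_0)\,\d\mm\le\int\Phi(A)\,\d\mm$. Since $\Phi$ is strictly increasing where it is finite, $A_0=A$. In the same way $B_0=B$.

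The right hand side of \eqref{eq:upper} integrates $A$ and $B$ against two functions bounded by a multiple of $\rho_\pi\in L^q$, so it is weakly continuous in $(A,B)$. Passing to the limit proves \eqref{eq:upper}. The last claim follows from $A|\dot\alpha|+B|\dot\beta|\le\|(A,B)\|_*|\dot\gamma|$.
\end{proof}

\subsection{From the product to the factors}
For $1<p<\infty$ the next statement is due to \cite{ERS2}. We give a different proof, which covers the endpoints.
\begin{proposition}\label{prop:lower}
If $f\in W^{1,p}(\X\times\Y)$, then $f\in J^{1,p}(\X,\Y)$ and $\|(|\D_\sx f|,|\D_\sy f|)\|_*\le|\D f|$.
\end{proposition}
\begin{proof}
Put $G=|\D f|$. Let $(\pi_j)$ and $(\eta_j)$ be the plans given by Lemma \ref{le:count} on $\X$ and $\Y$. Test \eqref{eq:wug} with the product of $\pi_j$ and the plan of constant curves distributed uniformly on a bounded set of positive measure in $\Y$. This shows that $\|(1,0)\|G$ is an $\sx$-gradient of $f$. By symmetry $f\in J^{1,p}(\X,\Y)$.

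Let $\pi,\eta$ be any test plans on $\X,\Y$. For $\pi\otimes\eta$-a.e.\ $(\alpha,\beta)$ the functions
\[
F(s,t):=f(\alpha_s,\beta_t),\qquad\Gamma_{a,b}(s,t):=G(\alpha_s,\beta_t)\big\|(a|\dot\alpha_s|,b|\dot\beta_t|)\big\|\quad(a,b\in\R)
\]
are integrable on $(0,1)^2$. If the segment from $(s,t)$ to $(s+a,t+b)$ lies in the square, the law of the curve $r\mapsto(\alpha_{s+ar},\beta_{t+br})$ is a test plan, and so are its normalized restrictions. Therefore, almost surely,
\[
|F(s+a,t+b)-F(s,t)|\le\int_0^1\Gamma_{a,b}(s+ar,t+br)\,\d r.
\]
By Fubini's theorem, for a.e.\ $(\alpha,\beta)$ this holds for all rational $a,b$ and a.e.\ admissible $(s,t)$. Replace $(a,b)$ by $(a,b)/n$ and let $n\to\infty$. We find that $F\in W^{1,1}((0,1)^2)$ and that, at a.e.\ point,
\begin{equation}\label{eq:dir}
|a\,\partial_sF+b\,\partial_tF|\le\Gamma_{a,b}\qquad\text{for all rational, hence all real, }a,b.
\end{equation}

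Define the measurable functions
\[
P(\alpha,s,y):=\frac{|\partial_sf(\alpha_s,y)|}{|\dot\alpha_s|},\qquad Q(x,\beta,t):=\frac{|\partial_tf(x,\beta_t)|}{|\dot\beta_t|},
\]
with $0/0:=0$; the numerators vanish a.e.\ where the denominators do. Fix $a,b>0$ with $\|(a,b)\|\le1$. Use \eqref{eq:dir} with the coefficients $\pm a/|\dot\alpha_s|$ and $\pm b/|\dot\beta_t|$, replaced by $0$ where the speed vanishes. This gives
\[
aP(\alpha,s,\beta_t)+bQ(\alpha_s,\beta,t)\le G(\alpha_s,\beta_t)\qquad\text{for a.e.\ }(\alpha,s,\beta,t).
\]
Taking for $\pi$ plans of constant curves, we see that $a^{-1}\big(G(\cdot,\beta_t)-bQ(\cdot,\beta,t)\big)$ is non-negative for a.e.\ $(\beta,t)$. Taking $\pi=\pi_j$ for all $j$, we see that it is a weak upper gradient of $f(\cdot,\beta_t)$. Hence, by Lemma \ref{le:partial}(i),
\[
bQ(x,\beta,t)\le(G-a|\D_\sx f|)(x,\beta_t)\qquad\text{for a.e.\ }(x,\beta,t).
\]
Now take for $\eta$ plans of constant curves and then the $\eta_j$. In the same way, $b^{-1}(G-a|\D_\sx f|)$ is a $\sy$-gradient of $f$. Thus $a|\D_\sx f|+b|\D_\sy f|\le G$, and we conclude by taking the supremum over a countable dense set of pairs $(a,b)$.
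\end{proof}

\subsection{Density of tensors and measurability of the sections}
\begin{theorem}\label{thm:dens}
Let $p\in[1,\infty)$. A function $f\in W^{1,p}(\X\times\Y)$ is in the norm closure of $W^{1,p}(\X)\otimes W^{1,p}(\Y)$ if and only if the maps $y\mapsto f(\cdot,y)\in W^{1,p}(\X)$ and $x\mapsto f(x,\cdot)\in W^{1,p}(\Y)$ are essentially separably valued.

In particular, if $W^{1,p}(\X)$ and $W^{1,p}(\Y)$ are separable, their algebraic tensor product is dense in $W^{1,p}(\X\times\Y)=J^{1,p}(\X,\Y)$.
\end{theorem}
\begin{proof}
By Lemma \ref{le:partial}(i), $y\mapsto\|f(\cdot,y)-u\|_{W^{1,p}}$ is measurable for each $u\in W^{1,p}(\X)$. So the condition in the statement says that $f$ belongs to the intersection of Bochner spaces
\[
\mathcal S:=L^p(\Y;W^{1,p}(\X))\cap L^p(\X;W^{1,p}(\Y)).
\]
This space contains the tensors, and it is closed by Theorem \ref{thm:main}. It remains to approximate a given $f\in\mathcal S$.

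Truncation and multiplication by products of Lipschitz cut-off functions preserve $\mathcal S$, because the differentials of the sections stay in a countably generated, hence separable, submodule. So we may assume that $f$ is bounded and has bounded support. It is then enough to approximate $f$ with respect to the finite measures of Remark \ref{re:finite}: afterwards we multiply by a product of cut-off functions equal to $1$ on the support of $f$. Thus we assume that the measures are finite.

\emph{Step 1: weakly compact sets.} Given finitely many $\omega_l\in L^p(T^*\X)$, consider
\[
C:=\Big\{\sum_la_l\omega_l:\ \|a_l\|_{L^\infty(\X)}\le1\Big\},\qquad\hat C:=\Big\{\sum_la_l\omega_l:\ \|a_l\|_{L^\infty(\X\times\Y)}\le1\Big\}.
\]
These are convex weakly compact subsets of $L^p(T^*\X)$ and $L^p(\Y;L^p(T^*\X))$ respectively. Indeed, $a\mapsto a\omega_l$ is a bounded linear map on the reflexive space $L^{p+1}(|\omega_l|^p\mm_\X)$, respectively $L^{p+1}(|\omega_l|^p\mm)$. We shall use Grothendieck's lemma \cite[Chapter XIII]{Die}: a subset of a Banach space which, for each $\delta>0$, lies within distance $\delta$ of some weakly compact set is relatively weakly compact.

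\emph{Step 2: the energy.} Take a sequence in $L^p(T^*\X)$ whose closure contains $\d(f(\cdot,y))$ for a.e.\ $y$. Long enough initial segments of it give, by dominated convergence, sets $C_j$ as in Step 1 with $\int\dist(\d(f(\cdot,y)),C_j)^p\,\d\mm_\Y\le4^{-j}$. Put
\[
\E(u):=\|\d u\|^p+\sum_{j\ge1}2^j\dist(\d u,C_j)^p\qquad\text{for }u\in L^2\cap S^p(\X),
\]
and $\E:=\infty$ elsewhere. Then $I<\infty$, and we claim that $\E$ is admissible.

Convexity and invariance under constants are clear. If $u_n\to u$ in $L^2$ and $\E(u_n)\le c$, then $(\d u_n)$ is relatively weakly compact by Step 1. By Mazur's lemma, suitable convex combinations $v_n$ tend to $u$ and have strongly convergent differentials. As $\d$ is closed, $\d v_n\to\d u$, and so $\E(u)\le c$. For the lattice inequality let $S=\{u\ge v\}$. The map
\[
(\omega,\omega')\mapsto(\chi_S\omega+\chi_{S^c}\omega',\ \chi_S\omega'+\chi_{S^c}\omega)
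\]
is linear, preserves $\|\omega\|^p+\|\omega'\|^p$ and $C_j\times C_j$, and sends $(\d u,\d v)$ to $(\d(u\vee v),\d(u\wedge v))$. This proves the claim.

Let $h_\tau$, $\tau\in(0,1)$, be given by Proposition \ref{prop:key}. These functions are in $W^{1,p}(\X)\otimes W^{1,p}(\Y)$, and $h_\tau\to f$ in $L^p$ as $\tau\to0$.

\emph{Step 3: compactness of the partial differentials.} Fix $j$, and let $c_k$ be a point of $C_j$ nearest to $\d\psi_k$. Then $\sum_k\lambda_kc_k\in\hat C_j$, and by (a)
\[
\Big\|\d_\sx h_\tau-\sum_k\lambda_kc_k\Big\|^p\le\int\sum_k\lambda_k\dist(\d\psi_k,C_j)^p\,\d\mm_\Y\le2^{-j}(I+1).
\]
So $\{\d_\sx h_\tau\}_\tau$ is relatively weakly compact in $L^p(\Y;L^p(T^*\X))$.

Formula \eqref{eq:T}, read with Bochner integrals, defines an operator $T=T_\tau$ on $L^p(\X;L^p(T^*\Y))$. It satisfies $|T\omega|\le T|\omega|$, so it is a contraction by \eqref{eq:jensen}. Since $\d g_i=M_i(\d_\sy f)$, the chain rule gives $\d_\sy h_\tau=T(\d_\sy f)$. Given $\delta>0$, pick a simple function $\omega=\sum_l\chi_{S_l}(x)\omega_l$ within distance $\delta$ of $\d_\sy f$. Then $\d_\sy h_\tau$ is within distance $\delta$ of
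\[
T\omega=\sum_lT(\chi_{S_l\times\Y})\,\omega_l,\qquad\text{where }0\le T(\chi_{S_l\times\Y})\le1.
\]
By Step 1, $T\omega$ lies in a weakly compact set independent of $\tau$. So $\{\d_\sy h_\tau\}_\tau$ is relatively weakly compact too.

By Mazur's lemma there are convex combinations of the $h_\tau$ which tend to $f$ in $L^p$ and whose two partial differentials converge strongly. By Theorem \ref{thm:main} they are Cauchy in $W^{1,p}(\X\times\Y)$, and so they converge to $f$ in that space.
\end{proof}

The first part of \cite[Assumption 2.5]{GR} always holds, by Theorem \ref{thm:main}. The second holds whenever $W^{1,2}(\X)$ and $W^{1,2}(\Y)$ are separable, since the cotangent modules are then separable. In general it fails, even when one factor is an interval.

\begin{example}\label{ex:nonsep}
Let $\X=[0,1]$. Let $\Y=\prod_{n\ge1}[0,2^{-n}]$, with the $\ell^1$ distance and the product of the normalized Lebesgue measures. The function $f(x,y)=\sum_ny_n\sin(nx)$ is Lipschitz on the compact space $\X\times\Y$. Splitting off the $n$-th factor of $\Y$ and using Proposition \ref{prop:lower}, we get, for distinct $x,x'\in(0,1]$,
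\[
|\d(f(x,\cdot))-\d(f(x',\cdot))|\ge\sup_n|\sin nx-\sin nx'|\ge1\qquad\mm_\Y\text{-a.e.}
\]
The last inequality holds because the Ces\`aro means of $(\sin nx-\sin nx')^2$ tend to $1$. Hence $x\mapsto\d(f(x,\cdot))$ is not essentially separably valued, even for convergence in measure. In particular, tensors are not dense in $W^{1,p}(\X\times\Y)$ for any $p<\infty$.
\end{example}

\subsection{Functions of bounded variation}
For $u\in L^1$ let $\Var(u)$ be the infimum of $\liminf_n\int\lip u_n$ over sequences of Lipschitz functions $u_n\to u$ in $L^1$, where $\lip$ is the asymptotic Lipschitz constant. This functional is convex and lower semicontinuous. Put $V_\sx(f):=\int\Var(f(\cdot,y))\,\d\mm_\Y(y)$, and define $V_\sy(f)$ symmetrically.

\begin{theorem}\label{thm:bv}
Let $\X\times\Y$ carry the Euclidean product distance. For all $f\in L^1(\X\times\Y)$,
\[
\max\{V_\sx(f),V_\sy(f)\}\le\Var(f)\le V_\sx(f)+V_\sy(f).
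\]
\end{theorem}
\begin{proof}
The first inequality follows from Fubini's theorem and Fatou's lemma. For the second, suppose that the right hand side is finite. Truncation does not increase $V_\sx$ or $V_\sy$, and a cut-off function $0\le\varphi\le1$ increases them by at most ${\rm Lip}(\varphi)\|f\|_{L^1}$. By lower semicontinuity we may thus assume that $|f|\le L$ and that $f$ has bounded support. Restricting the measures to large balls does not increase $V_\sx,V_\sy$. It leaves $\Var(f)$ unchanged, as one sees by multiplying the approximations by a cut-off function. So we may assume that the measures are finite.

Then $\E=\Var$ is admissible. To get the lattice inequality, add small constants to the approximations $u_n,v_n$ so that $\mm_\X(\{u_n=v_n\})=0$, and note that $\lip(u_n\vee v_n)+\lip(u_n\wedge v_n)=\lip u_n+\lip v_n$ on the open set $\{u_n\ne v_n\}$.

Let $h$ be given by Proposition \ref{prop:key}. By Jensen's inequality, $\sum_i\mm_\X(U_i)\Var(g_i)\le V_\sy(f)$. Choose bounded Lipschitz functions $\psi^m_k\to\psi_k$ and $g^n_i\to g_i$ realizing the variations, with $|g^n_i|\le L$. Then
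\[
\lip\Big(\sum_k\psi_k^m\Lambda_k(g^n)\Big)\le\sum_k\Lambda_k(g^n)\lip\psi^m_k+\sum_i\Big|\sum_k\psi_k^m\partial_i\Lambda_k(g^n)\Big|\lip g^n_i.
\]
Integrate, let $m\to\infty$ and use (c) at $t=g^n(y)$. Then let $n\to\infty$ and use (a). We obtain $\Var(h)\le V_\sx(f)+\tau+V_\sy(f)$, and we conclude by letting $\tau\to0$.
\end{proof}

\begin{example}\label{ex:bv}
The sum cannot be replaced by the Euclidean norm. Let $C\subset[0,1]$ be a Cantor set of length $1/2$, let $\delta\in(0,1/2)$, and give $\X=\Y=[0,1]$ the density $w=\chi_C+\delta\chi_{C^c}$. Take $f(x,y)=x+y$. The identity is a limit of monotone Lipschitz maps of $[0,1]$ that increase only off $C$, so $V_\sx(f)+V_\sy(f)\le\delta(1+\delta)$. On the other hand, every Lipschitz $u$ satisfies
\[
w(x)w(y)|\nabla u|\ge\delta\chi_C(y)|\partial_xu|+\delta\chi_C(x)|\partial_yu|\qquad\text{a.e.},
\]
whence $\Var(f)\ge\delta$. Thus $\Var(f)/(V_\sx(f)+V_\sy(f))\to1$ as $\delta\to0$, although $V_\sx(f)=V_\sy(f)$.
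\end{example}

\section{Second order calculus on the product space}
\subsection{Symmetry of mixed derivatives on arbitrary spaces}
Let $p\in[1,\infty)$. By Example \ref{ex:nonsep}, a partial differential need not be a strongly measurable map with values in the cotangent module. We therefore test it against vector fields with divergence, in the spirit of \cite{DiM}.

Let $L^q(T\X)$ be the dual module of $L^p(T^*\X)$; integration identifies it with the Banach dual \cite{Gig}. For $b\in L^q(T\X)$ write $\partial_bu:=\d u(b)\in L^1(\X)$. We say that $b\in D(\div_\X)$ if there is $\div b\in L^q(\X)$ with
\[
\int\partial_bu\,\d\mm_\X=-\int u\div b\,\d\mm_\X\qquad\forall u\in W^{1,p}(\X).
\]
By the Leibniz rule, $D(\div_\X)$ is stable under multiplication by the space ${\rm Lip}_{\sf bs}(\X)$ of Lipschitz functions with bounded support.

Let $b\in D(\div_\X)$, and let $F$ be Borel on $\X\times\Y$ with $F(\cdot,y)\in W^{1,p}(\X)$ for a.e.\ $y$. Then $\partial_b(F(\cdot,y))(x)$ has a jointly measurable version $\partial_bF$. Indeed, for $\varphi\in{\rm Lip}_{\sf bs}(\X)$ the quantity
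\[
\int\varphi\,\partial_b(F(\cdot,y))\,\d\mm_\X=-\int F(\cdot,y)\div(\varphi b)\,\d\mm_\X
\]
is measurable in $y$. Countably many such $\varphi$ separate the points of the separable space $L^1(\X)$, and so they generate its Borel $\sigma$-algebra. In the same way we define $\partial_cF$ for $c\in D(\div_\Y)$.

\begin{lemma}\label{le:fields}
There is a sequence $(b_j)\subset D(\div_\X)$ with the following property. If $u\in L^p(\X)$, $0\le G\in L^p(\X)$ and $|\int u\div b_j\,\d\mm_\X|\le\int G|b_j|\,\d\mm_\X$ for all $j$, then $G$ is a weak upper gradient of $u$.
\end{lemma}
\begin{proof}
Let $\pi_j$ be as in Lemma \ref{le:count}. On differentials of functions $v\in W^{1,p}(\X)$, the functional $\d v\mapsto\int v\sigma_{\pi_j}\,\d\mm_\X$ is well defined and is bounded by the seminorm $\omega\mapsto\int|\omega|\rho_{\pi_j}\,\d\mm_\X$. A Hahn--Banach extension is represented by a field $b_j$ with $|b_j|\le\rho_{\pi_j}$ and $\div b_j=-\sigma_{\pi_j}$. Now apply Lemma \ref{le:count}.
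\end{proof}

\begin{theorem}[Schwarz's theorem]\label{thm:schwarz}
Let $\X,\Y$ be metric measure spaces, $p\in[1,\infty)$, $f\in W^{1,p}(\X\times\Y)$ and $0\le H\in L^p(\X\times\Y)$. The following are equivalent:
\begin{itemize}
\item[i)] for every $b\in D(\div_\X)$ and a.e.\ $x$, the function $\partial_bf(x,\cdot)$ is in $W^{1,p}(\Y)$ and has $|b|(x)H(x,\cdot)$ as a weak upper gradient;
\item[ii)] for every $c\in D(\div_\Y)$ and a.e.\ $y$, the function $\partial_cf(\cdot,y)$ is in $W^{1,p}(\X)$ and has $|c|(y)H(\cdot,y)$ as a weak upper gradient.
\end{itemize}
If they hold, then $\partial_b\partial_cf=\partial_c\partial_bf$ $\mm$-a.e.\ for all such $b,c$.
\end{theorem}
\begin{proof}
By symmetry we may assume (i). Then $|\partial_c\partial_bf|\le H|b||c|$, and integrating by parts in one variable at a time gives
\begin{equation}\label{eq:swap}
\int\partial_cf\div b\,\d\mm=-\int f\div b\div c\,\d\mm=\int\partial_bf\div c\,\d\mm=-\int\partial_c\partial_bf\,\d\mm.
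\end{equation}
All the integrands are in $L^1$ by H\"older's inequality. Replacing $c$ by $\varphi c$ with $\varphi\in{\rm Lip}_{\sf bs}(\Y)$ multiplies the first and the last integrand by $\varphi(y)$. Hence, for a.e.\ $y$ and all $j$,
\[
\Big|\int\partial_cf(\cdot,y)\div b_j\,\d\mm_\X\Big|\le|c|(y)\int H(\cdot,y)|b_j|\,\d\mm_\X.
\]
Since $|\partial_cf|\le|c||\D_\sy f|$, we have $\partial_cf(\cdot,y)\in L^p(\X)$ for a.e.\ $y$, and Lemma \ref{le:fields} gives (ii).

Now \eqref{eq:swap} reads $\int(\partial_b\partial_cf-\partial_c\partial_bf)\,\d\mm=0$. Replacing $b,c$ by $\psi b,\varphi c$ multiplies the integrand by $\psi(x)\varphi(y)$. As $\psi\in{\rm Lip}_{\sf bs}(\X)$ and $\varphi\in{\rm Lip}_{\sf bs}(\Y)$ are arbitrary, the integrand vanishes.
\end{proof}

\begin{remark}
Let $p=2$ and let the spaces be infinitesimally Hilbertian. The hypothesis $\d_\sx f\in W^{1,2}(\Y;L^2(T^*\X))$ of \cite[Theorem 3.15]{GR} implies (i), with $H$ the Hilbert--Schmidt norm of $\d_\sy\d_\sx f$, by the chain rule of \cite[Proposition 3.13]{GR}. The identity in Theorem \ref{thm:schwarz} is then \eqref{eq:i2} evaluated on $b\otimes c$. Notice that (i) only asks for a bound on the operator norm.
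\end{remark}

\subsection{The spaces $H^{2,2}$ and $H^{1,2}_C$ on products of $\RCD$ spaces}
From now on $\X,\Y$ are $\RCD(K,\infty)$ spaces, $p=2$, and the product distance is Euclidean. We follow the notation of \cite{Gig,GR}. Thus $H^{2,2}$ is the closure of $D(\Delta)$ in $W^{2,2}$, and $H^{1,2}_C$ is the closure in $W^{1,2}_C$ of the span of the fields $g\nabla u$ with $g,u$ test functions. Bochner's inequality gives
\begin{equation}\label{eq:bochner}
\|u\|_{W^{2,2}}\le C_K\|(1-\Delta)u\|_{L^2}\qquad\forall u\in D(\Delta).
\end{equation}
We use the following results of Gigli and Rigoni.
\begin{itemize}
\item[-] \cite[Theorems 4.7 and 4.12]{GR}: a function $f\in W^{1,2}(\X\times\Y)$ is in $W^{2,2}$ if and only if a.e.\ section in either variable is in $W^{2,2}$, the partial Hessians are in $L^2(\mm)$, and $\d_\sy f\in W^{1,2}(\X;L^2(T^*\Y))$. In this case $|\Hess f|^2=|\Hess_\sx f|^2+|\Hess_\sy f|^2+2|\d_\sx\d_\sy f|^2$.
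\item[-] \cite[Theorems 4.15 and 4.18]{GR}: a field $v=(v_\sx,v_\sy)$ is in $W^{1,2}_C(T(\X\times\Y))$ if and only if $v_\sx\in L^2(\Y;W^{1,2}_C(T\X))\cap W^{1,2}(\Y;L^2(T\X))$ and $v_\sy$ satisfies the symmetric condition. The corresponding norms are equivalent.
\end{itemize}
Let $\hot$ denote the tensor product of Hilbert spaces. For a separable Hilbert module $\mathcal H$ over $\Y$, the space $W^{1,2}(\X;\mathcal H)$ is defined in \cite[Definition 3.7]{GR} by asking that the coordinates in a local Hilbert base be in $L^2(\Y;W^{1,2}(\X))$, with square summable norms. Hence, isometrically,
\begin{equation}\label{eq:ident}
W^{1,2}(\X;\mathcal H)=W^{1,2}(\X)\hot\mathcal H.
\end{equation}

\begin{theorem}\label{thm:H}
Let $\X,\Y$ be $\RCD(K,\infty)$ spaces.
\begin{itemize}
\item[i)] A function $f\in W^{2,2}(\X\times\Y)$ is in $H^{2,2}(\X\times\Y)$ if and only if $f(\cdot,y)\in H^{2,2}(\X)$ for a.e.\ $y$ and $f(x,\cdot)\in H^{2,2}(\Y)$ for a.e.\ $x$.
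\item[ii)] A field $v\in W^{1,2}_C(T(\X\times\Y))$ is in $H^{1,2}_C(T(\X\times\Y))$ if and only if $v_\sx(\cdot,y)\in H^{1,2}_C(T\X)$ for a.e.\ $y$ and $v_\sy(x,\cdot)\in H^{1,2}_C(T\Y)$ for a.e.\ $x$.
\end{itemize}
\end{theorem}
\begin{proof}
The `only if' parts are \cite[Propositions 4.13 and 4.19]{GR}, so we prove the converses. Put $V_0=L^2$, $V_1=W^{1,2}$, $V_2=H^{2,2}$, and let $V_{i,j}:=V_i(\X)\hot V_j(\Y)\subset L^2(\mm)$, with norm $\|\cdot\|_{i,j}$. On either factor, let $P=P_\mu$ be the spectral projection of $(1-\Delta)^{1/2}$ on $[1,\mu]$, and let $Q=1-P$. On $V_0$ and on $V_1$ the operator $Q$ is a contraction, and it tends to $0$ strongly as $\mu\to\infty$. By \eqref{eq:bochner} and the spectral theorem, $P\colon V_0\to V_2$ is bounded and
\begin{equation}\label{eq:PQ}
\|P\|_{V_1\to V_2}\le C_K\mu,\qquad\|Q\|_{V_1\to V_0}\le\mu^{-1}.
\end{equation}

(i) The map $u\mapsto(u,\d u)$ embeds $V_1(\Y)$ isometrically in $L^2(\Y)\oplus L^2(T^*\Y)$. So by \eqref{eq:ident}, $V_{1,1}$ is the space of $f\in W^{1,2}(\X\times\Y)$ with $\d_\sy f\in W^{1,2}(\X;L^2(T^*\Y))$, and $\|f\|_{1,1}^2=\|f\|^2_{W^{1,2}}+\|\d_\sx\d_\sy f\|^2_{L^2}$. By the results recalled above, the functions in $W^{2,2}(\X\times\Y)$ with sections in $H^{2,2}$ form the space
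\[
\mathcal V:=V_{2,0}\cap V_{1,1}\cap V_{0,2},
\]
whose norm is equivalent to that of $W^{2,2}$. The space $V_{2,2}$ embeds continuously in $\mathcal V$, and $D(\Delta_\X)\otimes D(\Delta_\Y)\subset D(\Delta_{\X\times\Y})$ is dense in $V_{2,2}$. Therefore $V_{2,2}\subset H^{2,2}(\X\times\Y)$.

Given $f\in\mathcal V$, we use the Boolean sum of the two projections, a device from approximation theory \cite{Gor}:
\[
f_\mu:=(P\otimes1)f+(1\otimes P)f-(P\otimes P)f\in V_{2,2}.
\]
The remainder $r_\mu:=f-f_\mu=(Q\otimes Q)f$ tends to $0$ in $V_{1,1}$. Moreover $r_\mu=(Q\otimes1)f-(Q\otimes P)(Q\otimes1)f$, and by \eqref{eq:PQ} the operator $Q\otimes P\colon V_{1,1}\to V_{0,2}$ has norm at most $C_K$. Hence
\[
\|r_\mu\|_{0,2}\le\|(Q\otimes1)f\|_{0,2}+C_K\|(Q\otimes1)f\|_{1,1}\to0.
\]
Symmetrically $\|r_\mu\|_{2,0}\to0$. So $f_\mu\to f$ in $W^{2,2}$, and $f\in H^{2,2}(\X\times\Y)$.

(ii) By symmetry it is enough to treat the field $(v_\sx,0)$. By assumption and \eqref{eq:ident},
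\[
v_\sx\in\big(H^{1,2}_C(T\X)\hot V_0(\Y)\big)\cap\big(L^2(T\X)\hot V_1(\Y)\big),
\]
and convergence in this intersection implies convergence in $W^{1,2}_C(T(\X\times\Y))$. The fields $(1\otimes P_\mu)v_\sx$ converge to $v_\sx$ in the intersection, and they lie in $H^{1,2}_C(T\X)\hot V_1(\Y)$. In the latter space the elements $(g\nabla u)\otimes\varphi$ span a dense subspace, where $g,u,\varphi$ are test functions and $\varphi$ has bounded support. Let $\tilde\varphi$ be a test function equal to $1$ on a neighbourhood of that support. As a field on $\X\times\Y$, such an element equals $(g\otimes\varphi)\nabla(u\otimes\tilde\varphi)$. This belongs to $H^{1,2}_C(T(\X\times\Y))$, because tensor products of test functions are test functions.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGS1} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below. \emph{Invent. Math.}, 195:289--391, 2014.
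\bibitem{AGS2} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. Metric measure spaces with Riemannian Ricci curvature bounded from below. \emph{Duke Math. J.}, 163:1405--1490, 2014.
\bibitem{AILP1} L.~Ambrosio, T.~Ikonen, D.~Lu\v{c}i\'c, and E.~Pasqualetto. Metric Sobolev spaces I: equivalence of definitions. arXiv:2404.11190.
\bibitem{AILP2} L.~Ambrosio, T.~Ikonen, D.~Lu\v{c}i\'c, and E.~Pasqualetto. Metric Sobolev spaces II: dual energies and divergence measures. arXiv:2510.12424.
\bibitem{APS} L.~Ambrosio, A.~Pinamonti, and G.~Speight. Tensorization of Cheeger energies, the space $H^{1,1}$ and the area formula for graphs. \emph{Adv. Math.}, 281:1145--1177, 2015.
\bibitem{CG} F.~Cipriani and G.~Grillo. Nonlinear Markov semigroups, nonlinear Dirichlet forms and applications to minimal surfaces. \emph{J. Reine Angew. Math.}, 562:201--235, 2003.
\bibitem{DiM} S.~Di~Marino. Sobolev and BV spaces on metric measure spaces via derivations and integration by parts. arXiv:1409.5620.
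\bibitem{Die} J.~Diestel. \emph{Sequences and series in Banach spaces}. Springer, 1984.
\bibitem{ERS1} S.~Eriksson-Bique, T.~Rajala, and E.~Soultanis. Tensorization of $p$-weak differentiable structures. arXiv:2206.05046.
\bibitem{ERS2} S.~Eriksson-Bique, T.~Rajala, and E.~Soultanis. Tensorization of quasi-Hilbertian Sobolev spaces. \emph{Rev. Mat. Iberoam.}, 40:565--580, 2024.
\bibitem{GGN} S.~Ghinassi, V.~Giri, and E.~Negrini. A step towards the tensorization of Sobolev spaces. arXiv:2305.05804.
\bibitem{Gig} N.~Gigli. Nonsmooth differential geometry---an approach tailored for spaces with Ricci curvature bounded from below. \emph{Mem. Amer. Math. Soc.}, 251(1196), 2018.
\bibitem{GH} N.~Gigli and B.-X.~Han. Sobolev spaces on warped products. \emph{J. Funct. Anal.}, 275:2059--2095, 2018.
\bibitem{GR} N.~Gigli and C.~Rigoni. Partial derivatives in the nonsmooth setting. arXiv:2012.03602.
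\bibitem{Gor} W.~J. Gordon. Blending-function methods of bivariate and multivariate interpolation and approximation. \emph{SIAM J. Numer. Anal.}, 8:158--177, 1971.
\bibitem{Lov} L.~Lov\'asz. Submodular functions and convexity. In \emph{Mathematical programming: the state of the art}, pages 235--257. Springer, 1983.
\bibitem{Pas} E.~Pasqualetto. Testing the Sobolev property with a single test plan. \emph{Studia Math.}, 264:149--179, 2022.
\end{thebibliography}
\end{document}
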